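\documentclass{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{frontmatter}
\title{Near-Linear Stable Sets or Polynomial Cliques in Graphs with No Long Induced Path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $k$ and every $\eps>0$, there is $c>0$ such that every $n$-vertex graph with no induced path $P_k$ has a stable set of size $n^{1-\eps}$ or a clique of size $n^{c}$. We also prove that such a graph has chromatic number at most $\omega^{3k^2\log_2\omega}$, where $\omega$ is its clique number.
\end{abstract}
\end{frontmatter}

All graphs are finite, simple and nonempty. We write $N(v)$ for the neighborhood of a vertex $v$, and $N[v]=N(v)\cup\{v\}$. For a set $X$ of vertices, $N(X)$ is the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=N(X)\cup X$. The stability number, clique number and chromatic number of the subgraph induced by $X$ are $\alpha(X)$, $\omega(X)$ and $\chi(X)$. A vertex $v$ is \emph{complete} to $X$ if $X\subseteq N(v)$, and two disjoint sets are \emph{anticomplete} if no edge joins them. A \emph{copy} of $H$ in $G$ is an injection from $V(H)$ to $V(G)$ preserving adjacency and non-adjacency, and $G$ is \emph{$H$-free} if there is none. The path on $k$ vertices is $P_k$, and $\log$ is the binary logarithm.

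Erd\H{o}s and Hajnal~\cite{EH} conjectured that for every $H$, the $H$-free graphs have cliques or stable sets of polynomial size. Bousquet, Lagoutte and Thomass\'e~\cite{BLT} obtained this conclusion when both $P_k$ and its complement are excluded, and Chudnovsky, Scott, Seymour and Spirkl~\cite{CSSS} extended their theorem to forests. With only the path excluded, Nguyen, Scott and Seymour settled the case of $P_5$~\cite{NSS7} and came close for all paths~\cite{NSS5}. The conjecture was recently proved for every $P_k$, independently by Huang, Zhou and Zhou~\cite{HZZ} and by Nguyen~\cite{Ng}, who also reports a proof by a team at Google. These theorems give a clique or a stable set of size $n^c$ for a small $c>0$. Stable sets of size $n^{1-o(1)}$ are known to exist when a forest is excluded and the clique number is fixed~\cite{NSStrees,BB}.

In this note we show that the stable set can be made almost linear while the clique remains polynomial. More precisely, every $P_k$-free graph on $n$ vertices satisfies
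\[
n\le \alpha^{1+\eps}\,\omega^{d(k,\eps)}\quad\text{for every }\eps>0,
\qquad\text{and}\qquad
\chi\le\omega^{3k^2\log\omega}.
\]
The first inequality (Theorem~\ref{main}) strengthens the Erd\H{o}s-Hajnal property for paths, and its proof does not assume that property. The second (Theorem~\ref{chi}) removes $\eps$, since $n\le\alpha\chi$, at the price of a quasi-polynomial in $\omega$. Quasi-polynomial bounds on $\chi$ were known for $P_5$~\cite{SSS} and $P_6$~\cite{HZZ6}. For longer paths the best bounds were exponential in $\omega$, from Gy\'arf\'as~\cite{Gy} to Oum~\cite{Oum}. A polynomial bound on $\chi$ is known for $P_5$~\cite{Ng5}; we do not obtain one for longer paths. To our knowledge, the first inequality is new for every $k\ge6$, and a quasi-polynomial bound on $\chi$ is new for every $k\ge7$.

We need two known tools, whose short proofs we recall. The first is Gy\'arf\'as' path argument, which also underlies~\cite{BLT}.

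\begin{theorem}[\cite{Gy}]\label{gyarfas}
Let $G$ be a connected $P_k$-free graph on $n$ vertices. Then:
\begin{itemize}
\item There is a set $S$ of at most $k$ vertices such that every component of $G-N[S]$ has at most $n/2$ vertices.
\item $\chi(G)\le k\max_v\chi(N[v])$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $C_0=V(G)$ and let $v_1$ be any vertex. Given $C_{i-1}$ and $v_i$, choose a component $C_i$ of $C_{i-1}\setminus N[v_i]$. As $C_{i-1}$ is connected and meets $N[v_i]$, some $v_{i+1}\in C_{i-1}\cap N(v_i)$ has a neighbor in $C_i$. The path $v_1v_2\dots$ is induced. If the first item fails, then for all $i\le k$ we can choose $C_i$ with more than $n/2$ vertices. If the second fails, we can choose it with $\chi(C_i)\ge\chi(G)-i\max_v\chi(N[v])>0$. In both cases we obtain a copy of $P_k$.
\end{proof}

The second tool is the method of Kleitman and Winston~\cite{KW} applied to a random sample. Buci\'c, Fox and Pham~\cite{BFP} used this combination for the Erd\H{o}s-Hajnal problem.

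\begin{lemma}\label{sample}
Let $\ell$ be an integer larger than a suitable absolute constant, and let $1\le t\le\ell$. Let $G$ be a graph on $n$ vertices in which every set $Y$ with $|Y|>tn/\ell$ contains a vertex $v$ with $|N[v]\cap Y|\ge|Y|/t$. If $x_1,\dots,x_\ell$ are independent uniformly random vertices, then $\alpha(\{x_1,\dots,x_\ell\})\le t\ln^3\ell$ with probability at least $7/8$.
\end{lemma}

\begin{proof}
Fix such a vertex $v(Y)$ for each such $Y$. Given a set $I$, start with $Y=V(G)$ and repeat the following while $|Y|>tn/\ell$: if $v=v(Y)$ is in $I$, record $v$ and delete $N[v]$ from $Y$; otherwise delete only $v$. Call the final set $Y_I$. The set $I_0$ of recorded vertices has size at most $u=\lceil t\ln\ell\rceil$, and $Y_I=Y_{I_0}$. If $I$ is stable, then $I\subseteq I_0\cup Y_{I_0}$.

Let $h=\lceil\frac12t\ln^3\ell\rceil$. Fix a set $J$ of at most $u$ indices and condition on the $x_j$ with $j\in J$. The probability that at least $h$ of the other $x_i$ lie in $Y_{\{x_j:j\in J\}}$ is at most $\binom{\ell}{h}(t/\ell)^h\le e^{-h}$. There are at most $(\ell+1)^u\le e^h/8$ sets $J$. So with probability at least $7/8$, every stable subset of the sample has size at most $u+h\le t\ln^3\ell$.
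\end{proof}

We turn to the first inequality. The key lemma finds a large set in which many vertices have polynomially many approximate twins, as they would in a graph of bounded VC-dimension. Its point is that the error $m^{-a}$ is an arbitrarily high power of the proportion $1/m$ of vertices that we keep. The repeated refinement of blocks is in the spirit of Nguyen's construction of pure blockades~\cite{Ng} and of the delayed decompositions of Bourneuf and Thomass\'e~\cite{BT}.

\begin{lemma}\label{twins}
For all integers $k\ge2$ and $a\ge1$, there is an integer $K$ with the following property. For every $P_k$-free graph $G$ on $n$ vertices and every integer $p\ge2$, there are an integer $m$ with $p\le m\le p^K$ and a set $X$ with $|X|\ge n/m$ such that, for at least half of the vertices $z\in X$, the set
\[
T(z)=\bigl\{z'\in X:\ |(N(z)\triangle N(z'))\cap X|\le|X|/m^a\bigr\}
\]
has size at least $n/p^K$.
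\end{lemma}

\begin{proof}
Let $g=(3a+6)(a+1)$. Let $m_0\ge\max(p,8)$ be the least integer such that $e^{-m/2}\le m^{-g}/4$ for all $m\ge m_0$, and put $m_{i+1}=m_i^{3a+6}$. We can choose $K$, depending only on $k$ and $a$, with $p^K\ge m_k^{g+a+4}$. If $n\le p^K$, then $X=V(G)$ and $m=m_0$ work, because $z\in T(z)$. So assume $n>p^K$.

An \emph{$i$-system} is a set $X$ with $|X|\ge n/m_i$, partitioned into at most $m_i^{a+2}$ \emph{blocks} of size at most $|X|/(2m_i^a)$, such that no induced path on $k-i$ vertices has its first vertex in one block and all its other vertices in a second block. Since $G$ is $P_k$-free, cutting $V(G)$ into at most $4m_0^a$ blocks of the required size gives a $0$-system. Take an $i$-system $X$ with $i\le k-2$ as large as possible. We claim that $X$ and $m=m_i$ satisfy the lemma.

Suppose not, and let $\lambda=m^{-g}=m_{i+1}^{-a-1}$. Some block $B^*$ has a subset $B$ with $|B|\ge|X|/(2m^{a+2})\ge n/(2m^{a+3})$ such that every $z\in B$ satisfies
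\[
|T(z)|<n/p^K\le\lambda|B|/4 .
\]
If $i=k-2$, the blocks are pairwise anticomplete, so $B\subseteq T(z)$ for $z\in B$, which is impossible. Hence $i<k-2$, and it suffices to construct an $(i+1)$-system.

Let $L=m^{a+1}$ and choose $w_1,\dots,w_L$ independently and uniformly in $X\setminus B^*$. The \emph{$t$-trace} of $z\in B$ is $\{j\le t: w_j\in N(z)\}$, and its \emph{$t$-cell} is the set of vertices of $B$ with the same $t$-trace. If $z'\in B\setminus T(z)$, at least $|X|/(2m^a)$ vertices of $X\setminus B^*$ are adjacent to exactly one of $z,z'$. So $z'$ lies in the $L$-cell of $z$ with probability at most $e^{-m/2}\le\lambda/4$, and this cell has expected size at most $\lambda|B|/2$. By Markov's inequality, we can fix $w_1,\dots,w_L$ so that at least half of the vertices $z\in B$ have an $L$-cell of size at most $\lambda|B|$.

Label each of these vertices by the least $t\ge1$ for which its $t$-cell has size at most $\lambda|B|$, together with the size of its $t$-trace. There are at most $2L^2$ labels. So the vertices with some label $(t,r)$ form a set $X'$ with
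\[
|X'|\ge\frac{|B|}{4L^2}\ge\frac{n}{8m^{3a+5}}\ge\frac n{m_{i+1}} .
\]
The set $X'$ is a union of $t$-cells, which we take as its blocks. Each has size at most $\lambda|B|\le4L^2\lambda|X'|\le|X'|/(2m_{i+1}^a)$. Each is one of at most two pieces of a $(t-1)$-cell of size more than $\lambda|B|$, so there are at most $2/\lambda\le m_{i+1}^{a+2}$ of them.

Let $C,C'$ be distinct blocks of $X'$. Their traces are distinct and have the same size, so some $w_j$ is complete to $C$ and has no neighbor in $C'$. Suppose that an induced path on $k-i-1$ vertices has its first vertex in $C$ and the others in $C'$. Putting $w_j$ in front gives an induced path on $k-i$ vertices with its first vertex in $X\setminus B^*$ and the others in $B^*$, which is forbidden. Thus $X'$ is an $(i+1)$-system, a contradiction.
\end{proof}

The next lemma will turn approximate twins into complete pairs. It is a variant of the lemma on two-labeled lifts of Huang, Zhou and Zhou~\cite{HZZ}. We follow their induction on arms, but we need no Ramsey argument and no assumption on the edges between the vertices $z'_x$. To \emph{substitute} $H$ for a vertex $u$ is to replace $u$ by a copy of $H$ whose vertices all inherit the neighbors of $u$. Given $k\ge4$, let $Q_0=P_{k-1}$, let $Q_{r+1}$ be obtained by substituting $Q_r$ for every vertex of $P_{k-1}$, and let $Q=Q_{k-2}$.

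\begin{lemma}\label{lift}
Let $k\ge4$ and let $x\mapsto z_x$ be a copy of $Q$ in a graph $G$. Let $v$ and $z'_x$ $(x\in V(Q))$ be vertices of $G$, not necessarily distinct, such that:
\begin{itemize}
\item $v$ is adjacent to every $z_x$ and to no $z'_x$.
\item For $x\ne y$, the vertices $z'_x$ and $z_y$ are adjacent if and only if $xy\in E(Q)$.
\end{itemize}
Then $G$ contains a copy of $P_k$.
\end{lemma}

\begin{proof}
Call a sequence of vertices a \emph{chain} if two terms are adjacent exactly when they are consecutive. In a chain with at least four terms, any two terms have different neighborhoods, so the chain is an induced path. Suppose then that no chain has $k$ terms.

An \emph{$r$-part} is one of the copies of $Q_r$ arising in the construction of $Q$. Mark one end of every $0$-part. If $x,y$ are distinct non-adjacent marked vertices, then $z'_x$ and $z'_y$ are non-adjacent. Otherwise, writing $x,x_2,\dots,x_{k-1}$ for the $0$-part of $x$, the sequence $z'_y,z'_x,z_{x_2},\dots,z_{x_{k-1}}$ would be a chain.

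An \emph{$r$-arm} is a chain $z_{x_0},z'_{x_1},\dots,z'_{x_r}$ in which all the $x_i$ are marked. We show by induction on $r\le k-2$ that every $r$-part contains the indices of an $r$-arm. This is clear for $r=0$. Consider an $(r+1)$-part, made of the $r$-parts $S_1,\dots,S_{k-1}$ in their order along the path. For $j\ge r+1$, choose any marked $y_j\in S_j$. For $j=r,\dots,1$ in turn, take an $r$-arm $z_{x_0},z'_{x_1},\dots,z'_{x_r}$ with indices in $S_j$. The sequence
\[
z'_{x_r},\dots,z'_{x_1},\ z_{x_0},\ z'_{y_{j+1}},\ z_{y_{j+2}},\dots,z_{y_{k-1}}
\]
has $r+k-j\ge k$ terms, so it is not a chain. The only possible reason is that $z'_{y_{j+1}}$ is adjacent to some $z'_{x_i}$ with $i\ge1$, and we set $y_j=x_i$. At the end, $z_{y_{r+2}},z'_{y_{r+1}},\dots,z'_{y_1}$ is an $(r+1)$-arm, by the previous paragraph.

Finally, $v$ followed by a $(k-2)$-arm is a chain with $k$ terms, a contradiction.
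\end{proof}

We can now prove the main theorem. Choosing a densest large set and extracting pairwise complete sets from it is a form of the iterative sparsification of Nguyen, Scott and Seymour~\cite{NSS6,NSS7}.

\begin{theorem}\label{main}
For every $k\ge2$ and every $\eps\in(0,1]$, there is $d\ge1$ such that every $P_k$-free graph $G$ on $n$ vertices satisfies
\[
n\le\alpha(G)^{1+\eps}\,\omega(G)^d .
\]
In particular, $G$ has a stable set of size at least $n^{1-\eps}$ or a clique of size at least $n^{\eps^2/d}$.
\end{theorem}

\begin{proof}
The second statement follows from the first, which we prove by induction on $k$. For $k\le3$, the graph is a disjoint union of cliques and $n\le\alpha(G)\omega(G)$. Let $k\ge4$. Put $\gamma=\eps/8$, let $d'$ be the exponent given by induction for $k-1$ and $\gamma$, and let $b=\lceil2d'/\gamma^2\rceil$. Let $p_0\ge16$ be an integer that is large in terms of $k,\eps,d'$ and $b$. The constants $C,a,K$ introduced below also depend only on $k$ and $\eps$. We choose $d$ last, large in terms of all of these.

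Let $G$ be a counterexample with as few vertices as possible. Write $\alpha=\alpha(G)$, $\omega=\omega(G)$ and $\mu(Y)=|Y|/n$. Clearly $\omega\ge2$. By minimality, every nonempty set $Y$ satisfies $\mu(Y)\le(\alpha(Y)/\alpha)^{1+\eps}(\omega(Y)/\omega)^d$, and hence
\begin{equation}\label{min}
\alpha(Y)\ge\mu(Y)^{1/(1+\eps)}\alpha\qquad\text{and}\qquad\omega(Y)\ge\mu(Y)^{1/d}\omega .
\end{equation}

Call a nonempty set $F$ \emph{$q$-dense} if $|F\setminus N(v)|\le|F|/q$ for all $v\in F$. Such a set contains a clique of size $q$, chosen greedily, and $V(G)$ is $1$-dense. So there is a largest integer $q$ for which some $q$-dense set $F$ has $\mu(F)\ge q^{-b}$, and $q\le\omega$. Put $p=\max(q,p_0)$ and $P=p^{b+2}$. Note that
\begin{equation}\label{big}
n>\omega^d\ge p^{\,d/\log p_0}.
\end{equation}

\medskip\noindent\textbf{Claim 1.} \emph{Every nonempty set $Y$ contains a vertex $v$ with $|N[v]\cap Y|\ge\frac1{4k}(\mu(Y)/2)^{1+1/\eps}\,|Y|$.}

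\smallskip
Define $\lambda$ by $\max_{v\in Y}|N[v]\cap Y|=\lambda|Y|/(4k)$. Start from $G[Y]$ and, while some component has more than $\lambda|Y|$ vertices, split it using the first item of Theorem~\ref{gyarfas}. Each split deletes at most $\lambda|Y|/4$ vertices. For each $i\ge0$, the split components whose size lies in $(2^i\lambda|Y|,2^{i+1}\lambda|Y|]$ are pairwise disjoint. So there are at most $\sum_i2^{-i}/\lambda=2/\lambda$ splits, and at least half of $Y$ survives. Every final component $D$ has $\mu(D)\le\lambda$, so by~\eqref{min},
\[
1\ge\sum_D\frac{\alpha(D)}\alpha\ge\sum_D\mu(D)^{1/(1+\eps)}\ge\lambda^{-\eps/(1+\eps)}\,\frac{\mu(Y)}2 .
\]
Thus $\lambda\ge(\mu(Y)/2)^{1+1/\eps}$, which proves Claim 1.

\medskip
For a positive integer $C$, say that a graph $H$ is \emph{$C$-abundant} if the following holds: for every integer $m\ge p$ with $m^C\le n$ and every set $Z$ with $\mu(Z)\ge1/m$, a uniformly random map from $V(H)$ to $Z$ is a copy of $H$ with probability at least $m^{-C}$.

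\medskip\noindent\textbf{Claim 2.} \emph{The graph $Q$ is $C$-abundant for some $C$ depending only on $k$ and $b$.}

\smallskip
We first show that $P_{k-1}$ is $(2bk+2)$-abundant. Given $m$ and $Z$, let $\ell=m^{2b}$, which is large because $m\ge p_0$. Draw $\ell$ independent uniform vertices of $Z$, and let $S$ be the set they form. Two draws coincide with probability at most $\ell^2m/n\le1/4$.

If $Y\subseteq Z$ and $|Y|>\ell^{-\gamma}|Z|$, then $\mu(Y)\ge\ell^{-2\gamma}$. Since $2\gamma(1+1/\eps)\le1/2$ and $1-\gamma\ge7/8$, Claim 1 shows that Lemma~\ref{sample} applies to $G[Z]$ with $t=\ell^{1-\gamma}$. If $Y\subseteq Z$ and $|Y|>m^2|Z|/\ell$, then $\mu(Y)\ge(m^2)^{-b}$, so $Y$ is not $m^2$-dense, because $m^2>q$. Hence Lemma~\ref{sample} applies to the complement of $G[Z]$ with $t=m^2=\ell^{1/b}$. With probability at least $1/2$ we therefore have
\[
|S|=\ell,\qquad\alpha(S)\le\ell^{1-\gamma}\ln^3\ell,\qquad\omega(S)\le\ell^{1/b}\ln^3\ell .
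\]
In this event $\alpha(S)^{1+\gamma}\omega(S)^{d'}\le\ell^{1-\gamma^2/2}(\ln\ell)^{6+3d'}<|S|$, so $S$ contains a copy of $P_{k-1}$ by the choice of $d'$. By the union bound, a random map from $V(P_{k-1})$ to $Z$ is a copy with probability at least $\ell^{1-k}/2\ge m^{-2bk-2}$, as required.

It remains to see that abundance is preserved by substitution, for which we use the counting argument of Alon, Pach and Solymosi~\cite{APS}. Let $H_1$ be $C_1$-abundant, let $H_2$ be $C_2$-abundant with $h$ vertices, and let $H$ be obtained by substituting $H_2$ for a vertex $u$ of $H_1$. We show that $H$ is $C$-abundant for $C=(C_1+1)(h+1)+(C_1+2)C_2$. Given $m$ and $Z$, map $H_1-u$ randomly to $Z$, and let $E\subseteq Z$ be the set of images of $u$ that complete this map to a copy of $H_1$. The expectation of $|E|/|Z|$ is at least $m^{-C_1}$. So with probability at least $m^{-C_1-1}$ we have $|E|\ge m^{-C_1-1}|Z|\ge n/m^{C_1+2}$. In that case, a random map from $V(H_2)$ to $Z$ has its image in $E$ with probability at least $m^{-(C_1+1)h}$. Given this, it is a copy of $H_2$ with probability at least $m^{-(C_1+2)C_2}$. Multiplying the three bounds proves Claim 2.

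\medskip
Let $a=3C+2+|V(Q)|^2$, and let $K$ be given by Lemma~\ref{twins} for $k$ and $a$. By~\eqref{big} and the choice of $d$, we have $n\ge P^{3KC}$.

\medskip\noindent\textbf{Claim 3.} \emph{Every set $Z$ with $\mu(Z)\ge1/P$ contains a vertex $z$ and a set $T$ with $\mu(T)\ge P^{-K-1}$ such that all but at most $2n/P$ of the neighbors of $z$ in $G$ are complete to $T$.}

\smallskip
Apply Lemma~\ref{twins} to $G[Z]$, with $P$ in place of $p$. We obtain $m\in[P,P^K]$, a set $X\subseteq Z$ with $\mu(X)\ge m^{-2}$, and a set $X_0\subseteq X$ with $|X_0|\ge|X|/2$ such that $\mu(T(z))\ge P^{-K-1}$ for all $z\in X_0$. For $v\in V(G)$, let $Z_v$ be the set of $z\in X_0\cap N(v)$ such that $v$ is not complete to $T(z)$.

Suppose that $|Z_v|\ge|X|/m$ for some $v$. For each $z\in Z_v$, fix $z'\in T(z)\setminus N(v)$. Let $x\mapsto z_x$ be a uniformly random map from $V(Q)$ to $Z_v$. Since $\mu(Z_v)\ge m^{-3}$, it is a copy of $Q$ with probability at least $m^{-3C}$, by Claim 2. For $x\ne y$, the vertex $z_y$ is independent of $z_x$, so it lies in $N(z_x)\triangle N(z'_x)$ with probability at most $m^{-a}|X|/|Z_v|\le m^{1-a}$. As $|V(Q)|^2m^{1-a}<m^{-3C}$, there is a copy of $Q$ for which this happens for no pair $x\ne y$. Lemma~\ref{lift} then gives a copy of $P_k$, which is impossible.

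Thus $\sum_v|Z_v|\le n|X|/m$, and some $z\in X_0$ belongs to at most $2n/m\le2n/P$ of the sets $Z_v$. Taking $T=T(z)$ proves Claim 3.

\medskip
Assume first that $q\ge p_0$, so that $p=q$. Let $F_0$ be a $q$-dense set with $\mu(F_0)\ge q^{-b}$. For $i=0,\dots,\lfloor q/4\rfloor$, apply Claim 3 to $F_i$ to obtain $z_i$ and $T_i$, and let $F_{i+1}$ be the set of vertices of $F_i$ that are complete to $T_i$. Each step loses at most $|F_0|/q+2n/P\le2|F_0|/q$ vertices. So $|F_i|\ge|F_0|/2\ge n/P$ for $i\le q/4$, and all these applications are valid. The sets $T_i$ are pairwise complete, and there are more than $q/4$ of them. By~\eqref{min} and the choice of $d$, each contains a clique of size at least $P^{-(K+1)/d}\omega\ge\omega/\sqrt q$. Since $q\ge16$, the union of these cliques is a clique of size more than $\omega$, a contradiction.

Assume now that $q<p_0$, so that $P=p_0^{b+2}$ is a constant. By Claim 1 and the choice of $p_0$, every set of at least $n/2$ vertices contains a vertex $v$ with $|N[v]|\ge4n/P$. So we may apply Claim 3 to the set of all such vertices. This gives a set $T$ with $\mu(T)\ge P^{-K-1}$ and a set $U$ of at least $2n/P-1\ge n/P$ vertices complete to $T$. By~\eqref{min} and the choice of $d$,
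\[
\omega\ge\omega(T)+\omega(U)\ge2P^{-(K+1)/d}\omega>\omega .
\]
This contradiction completes the proof.
\end{proof}

We now bound the chromatic number. As in~\cite{SSS}, the plan is to divide the clique number by two at the cost of a polynomial factor. The obstacle is that the graph may break into many pieces along cutsets of small chromatic number. The following lemma colors the graphs that arise in this way.

\begin{lemma}\label{levels}
Let $k\ge3$ and let $G$ be a $P_k$-free graph with clique number at most $\omega$. Suppose that each vertex $x$ has an integer level $\iota(x)$, and that some unordered pairs of distinct vertices, including all edges, are called \emph{close}. Let $Y(x)$ be the set of vertices close to $x$ and not adjacent to $x$. Suppose that, for some $c$:
\begin{itemize}
\item[(a)] $\chi(\{y\in N[x]:\iota(y)\ge\iota(x)\})\le c$ for every $x$.
\item[(b)] $\chi(Y(x))\le c$ for every $x$.
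\item[(c)] If $xy$ is an edge, $\iota(x)<\iota(y)<\iota(z)$, and $z$ is close to $x$, then $z$ is close to $y$.
\end{itemize}
Then $\chi(G)\le k^2\omega^{k-1}c$.
\end{lemma}

\begin{proof}
Write $y\to x$ if $xy$ is an edge and $\iota(y)>\iota(x)$. A path $v_1\to\dots\to v_r$ is \emph{clean} if no two non-consecutive vertices of it are close. Clean paths are induced. The \emph{depth} of $y\to x$ is the largest number of vertices of a clean path ending with $y\to x$, so it lies between $2$ and $k-1$. For $2\le r\le k-1$, let $K_r(x)$ be a largest clique among the vertices $y$ such that $y\to x$ has depth at least $r$. Classify the vertices $x$ by the vector $(|K_2(x)|,\dots,|K_{k-1}(x)|)$. Its entries lie in $\{0,\dots,\omega-1\}$, so there are at most $\omega^{k-2}$ classes.

Let $y\to x$ have depth $r$, with $x$ and $y$ in the same class. We claim that $x\in Y(z)$ for some $z\in K_r(y)$. Suppose not. Let $z\in K_r(y)$, and take a clean path with at least $r$ vertices ending with $z\to y$. Its vertices before $z$ are not close to $y$, so by (c) they are not close to $x$. Thus $z$ is close to $x$, since otherwise appending $x$ would show that $y\to x$ has depth more than $r$. As $x\notin Y(z)$, we have $z\to x$, and replacing $y$ by $x$ in the path shows that $z\to x$ has depth at least $r$. This holds for all $z\in K_r(y)$, so the clique $K_r(y)\cup\{y\}$ shows that $|K_r(x)|>|K_r(y)|$, a contradiction.

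Hence, within its class, the closed neighborhood of $y$ is covered by the set in (a) and by at most $(k-2)(\omega-1)$ sets $Y(z)$. Its chromatic number is therefore at most $k\omega c$. By Theorem~\ref{gyarfas}, applied to each component, every class has chromatic number at most $k^2\omega c$.
\end{proof}

\begin{lemma}\label{halve}
Let $k\ge3$ and let $G$ be a $P_k$-free graph with clique number $\omega\ge2$. Suppose that $\chi(X)\le s$ for every set $X$ with $\omega(X)\le\omega/2$. Then $\chi(G)\le(3k^2\omega^k)^ks$.
\end{lemma}

\begin{proof}
Note that $s\ge1$, and put $m_j=(3k^2\omega^k)^{j-1}s$. A path \emph{leaves} a set $A$ if its first vertex, and no other, lies in $A$. A \emph{$j$-core} of a set $O$ is a set $B\subseteq O$ with $\chi(B)>2\omega m_j$ and the following property: for every set $A$ that meets $B$ and satisfies $\chi(B\setminus A)>m_j$, some induced path on $j$ vertices of $O$ leaves $A$. A $j$-core of $O$ is also a $j$-core of every superset of $O$.

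We prove by induction on $j$ that every set $O$ with $\chi(O)>m_{j+1}$ has a $j$-core. This gives $\chi(G)\le m_{k+1}$, as desired, because a $k$-core yields a copy of $P_k$ when $A$ consists of one of its vertices. For $j=1$ we can take $B=O$. Assume the statement for $j$, and write $m=m_j$ and $m'=m_{j+1}$. Let $O$ be a set with no $(j+1)$-core. We must show that $\chi(O)\le m_{j+2}$. From now on we work in $G[O]$.

For a set $B$ with $\chi(B)>2\omega m$, let
\[
D(B)=\{u\in O:\ \chi(B\setminus N(u))\le m\}.
\]
If $D(B)$ contained a clique of size more than $\omega/2$, the common neighbors of this clique would have chromatic number at most $s$, and then $\chi(B)\le s+\omega m\le2\omega m$. Hence $\chi(D(B))\le s$. In particular $B\not\subseteq D(B)$, and we fix a component $R(B)$ of $O\setminus D(B)$ that meets $B$. Call a set $F\subseteq O$ \emph{closed} if $R(B)\subseteq F$ for every $j$-core $B$ of $F$. The set $O$ is closed, and so is the intersection of two closed sets.

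\medskip\noindent\textbf{Claim 1.} \emph{If no induced path on $j+1$ vertices of $O$ leaves $A$, then $O\setminus A$ is closed.}

\smallskip
Suppose that $B$ is a $j$-core of $O\setminus A$ and that $R(B)$ meets $A$. Let $W=w_1\dots w_t$ be a shortest path in $R(B)$ from $A$ to $N[B]$. Then $W$ is induced, leaves $A$ and is disjoint from $B$, and $w_t$ is its only vertex with a neighbor in $B$. As $w_t\notin D(B)$, the set $N[W]$ meets $B$ and $\chi(B\setminus N[W])>m$. So some induced path $u_1\dots u_j$ in $O\setminus A$ leaves $N[W]$. We may assume that $u_1$ is not on $W$: for $j\ge2$ this follows from $u_2\notin N[W]$, and for $j=1$ we can take $u_1\in B$. Let $w_i$ be the first neighbor of $u_1$ on $W$. Then $w_1\dots w_iu_1\dots u_j$ is an induced path leaving $A$, and its first $j+1$ vertices contradict the hypothesis. This proves Claim 1.

\medskip\noindent\textbf{Claim 2.} \emph{Every $X\subseteq O$ with $\chi(X)>m'$ contains a set $B$ with $\chi(B)>2\omega m$ and $\chi(R(B)\cap X)\le2\omega m'$.}

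\smallskip
Let $F$ be a minimal closed set with $\chi(F\cap X)>m'$. Suppose that $\chi(F\cap X)>2\omega m'$. Since $F\cap X$ is not a $(j+1)$-core of $O$, some set $A$ as in Claim 1 meets $F\cap X$ and satisfies $\chi((F\cap X)\setminus A)>m'$. Then $F\setminus A$ contradicts the minimality of $F$. So $\chi(F\cap X)\le2\omega m'$. By induction, $F\cap X$ has a $j$-core $B$, and $R(B)\subseteq F$ because $F$ is closed. This proves Claim 2.

\medskip
Let $X_1=O$. While $\chi(X_i)>m'$, take $B_i\subseteq X_i$ as in Claim 2, and put $R_i=R(B_i)$ and $X_{i+1}=X_i\setminus R_i$. The process stops, since $R_i$ meets $X_i$. Let $O'$ be the union of the sets $R_i$, so that $\chi(O\setminus O')\le m'$. Observe that $N(R_i)\subseteq D(B_i)$.

Any two of the sets $R_i$ are nested or anticomplete. Indeed, let $i<l$. As $B_l$ is disjoint from $R_i$, the neighbors in $B_l$ of a vertex $u\in R_i$ lie in $D(B_i)$. So $\chi(B_l\setminus N(u))>2\omega m-s\ge m$. Thus the connected set $R_i$ avoids $D(B_l)$, and lies either in $R_l$ or in another component of $O\setminus D(B_l)$.

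For $x\in O'$, let $\iota(x)$ be the least $i$ with $x\in R_i$. Call two distinct vertices of $O'$ close if they are adjacent or both belong to $N(R_i)$ for some $i$. We check the hypotheses of Lemma~\ref{levels} for $G[O']$, with $c=2\omega m'+s$.

For (a), if $\iota(x)=i$, the set in question is contained in $(R_i\cap X_i)\cup D(B_i)$.

For (b), we may assume $\chi(Y(x))>m'$. Let $B$ be given by Claim 2 for $X=Y(x)$. Since $x$ has no neighbor in $B$, we have $x\notin D(B)$. Let $y\in Y(x)\setminus D(B)$. For some $i$, both $x$ and $y$ lie in $D(B_i)$, so their common neighbors in $B_i$ have chromatic number more than $2\omega m-2m\ge s$. One of these common neighbors is therefore outside $D(B)$. Hence all of $Y(x)\setminus D(B)$ lies in the component of $O\setminus D(B)$ containing $x$. Since $B\subseteq Y(x)$, this component is $R(B)$, and so $\chi(Y(x))\le2\omega m'+s$.

For (c), let $l=\iota(x)$. Neither $y$ nor $z$ is in $R_l$, and $y\in N(R_l)$, so it suffices to find a neighbor of $z$ in $R_l$. If $z$ is adjacent to $x$, we are done. Otherwise $x,z\in N(R_i)$ for some $i$. Then $x\in R_l\setminus R_i$ has a neighbor in $R_i$, which forces $R_i\subseteq R_l$. So $z$ has a neighbor in $R_l$.

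Lemma~\ref{levels} now gives
\[
\chi(O)\le m'+k^2\omega^{k-1}(2\omega m'+s)\le3k^2\omega^km'=m_{j+2},
\]
which completes the induction.
\end{proof}

\begin{theorem}\label{chi}
For every $k\ge2$, every $P_k$-free graph $G$ with clique number $\omega$ satisfies $\chi(G)\le\omega^{3k^2\log\omega}$.
\end{theorem}

\begin{proof}
We use induction on $\omega$. The case $\omega=1$ is trivial, so let $\omega\ge2$, which implies $k\ge3$. By induction, Lemma~\ref{halve} applies with $s=\omega^{3k^2(\log\omega-1)}$. Since $3k^2\le4^k\le\omega^{2k}$, it gives $\chi(G)\le\omega^{3k^2}s=\omega^{3k^2\log\omega}$.
\end{proof}

\end{document}
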